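\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoA}{Theorem 1}
\newtheorem*{theoB}{Theorem 2}
\newtheorem*{theoC}{Theorem 3}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{convention}[theo]{Convention}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\Ck}{\stackrel{C_k}{\sim}}
\title{The classification of links up to $C_k$-moves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $k$, we classify links with any number of components up to Habiro's $C_k$-equivalence, by a computable system of Diophantine equations whose solvability is decidable. For $k=4$ we give the system in closed form. We also show that $C_k$-equivalence classes of links are separated by finite type invariants with finite coefficients, although not in bounded degree. Hence two links share all finite type invariants if and only if they are $C_k$-equivalent for all $k$, which proves a conjecture of Melikhov. Along the way, we obtain the Goussarov--Habiro conjecture for string links for $k\le 11$.
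\end{abstract}
\maketitle

\section{Introduction}

The $C_k$-moves of Goussarov and Habiro \cite{G,H} generate a sequence of equivalence relations on links which approximate isotopy more and more closely. The first three are the crossing change, the delta move and the clasp-pass move. Two knots are $C_k$-equivalent exactly when they share all finite type invariants of degree $<k$. The \emph{Goussarov--Habiro conjecture} predicts the same for string links, and is proved for $k\le5$ in \cite{MY10}. For links the statement is false: invariants of degree $2$ do not distinguish the Borromean rings from the unlink, although these are not $C_3$-equivalent \cite[Prop.~7.4]{H}.

Links have therefore been classified one value of $k$ at a time. For $k=2$ the linking numbers suffice \cite{Mat,MN}. The case $k=3$ was settled by Meilhan and Yasuhara \cite[Thm.~1]{MY24}, after partial results in \cite{TY}. For $k=4$, classifications are known for $2$-component links, $3$-component Brunnian links and $C_3$-trivial links \cite{MY08}. For general $k$, Habegger and Meilhan \cite{HM} identified the set of $C_k$-classes with an orbit space, following Habegger and Lin \cite{HL90,HL98}, but did not compute the group or its action. The present paper treats all values of $k$.

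\medskip
Let us fix some notation. Links are ordered and oriented. Choose points $p_1,\dots,p_{2n}$, in this order, on a diameter of $D^2\times\{0\}$. An $n$-component \emph{bottom tangle} $\sigma$ consists of disjoint arcs $\sigma_i\subset D^2\times[0,1]$ running from $p_{2i-1}$ to $p_{2i}$. Its \emph{closure} $\widehat\sigma$ is obtained by joining the two ends of each arc. In the statements below, $L$ and $L'$ are $n$-component links, and $\sigma$ and $\sigma'$ are any bottom tangles with closures $L$ and $L'$.

\begin{theoA}
There is an algorithm which, given $n$ and $k$, produces an integer $d$, a finitely generated abelian group $M$, a computable $M$-valued invariant $v$ of degree $\le d$ of $n$-component bottom tangles, and unipotent automorphisms $A_1,\dots,A_r$ of $M$, with the following property. The links $L$ and $L'$ are $C_k$-equivalent if and only if the polynomial system
\[ v(\sigma')=v(\sigma)\,A_1^{x_1}\cdots A_r^{x_r} \]
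has a solution over $\Z$. The existence of a solution is decided by solving at most $d$ successive linear systems over $\Z$. For $k\le 11$ one can take $d=k-1$.
\end{theoA}

In particular, $C_k$-equivalence of links is decidable, uniformly in $n$ and $k$. Our second result is a classification by invariants of the links themselves.

\begin{theoB}
\begin{enumerate}
\item The links $L$ and $L'$ are $C_k$-equivalent if and only if, for every prime $p$, they share all $\Z/p$-valued finite type invariants that are unchanged by $C_k$-moves.
\item For all $n\ge3$ and all $d$, there are two $n$-component links which share all finite type invariants of degree $\le d$, and which are neither $C_3$-equivalent nor link-homotopic.
\end{enumerate}
\end{theoB}

A typical invariant in (1), for $k=3$, is $\mu(123)\prod_{i<j\le 3}(1-\mu(ij)^{p-1})\bmod p$. By (2), the degree in (1) cannot be bounded in terms of $n$ and $k$ when $n,k\ge3$.

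\begin{cor}\label{cor:all}
Two links share all finite type invariants if and only if they are $C_k$-equivalent for every $k$.
\end{cor}

A $C_{d+1}$-move on a link is the closure of a $C_{d+1}$-move on a string link. Hence two links sharing all finite type invariants are, for each $d$, joined by a chain in which consecutive links are closures of string links sharing all invariants of degree $\le d$. This is Melikhov's Conjecture (HM) \cite{Mel}, a precise form of the integral version of \cite[Problem~5.4]{HM}.

\medskip
For $k=4$, the system can be written in terms of classical invariants. Let $F$ be the free group on $m_1,\dots,m_n$, let $(F_q)$ be its lower central series, and set $[a,b]=aba^{-1}b^{-1}$. Let $\lambda_i,\lambda_i'\in F/F_4$ be the longitudes of $\sigma$ and $\sigma'$ (see Section~\ref{sec:milnor}). They encode the Milnor invariants $\mu$ of length $\le4$. Set $c_i=[m_i,\lambda_i^{-1}]$.

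Let $a_j$ be the $j$th coefficient of the Conway polynomial, and let $v_3$ be the usual knot invariant of degree $3$. For $i<j$, let $w_\sigma(ij)$ be the value of $a_2$ on the knot obtained from $\sigma_i\cup\sigma_j$ by joining $p_{2i}$ to $p_{2j-1}$ and $p_{2j}$ to $p_{2i-1}$, using two nested planar arcs below the tangle.

The abelian group $F_2/F_4$ is a $\Z F$-module via $g*c=gcg^{-1}$. We define Fox derivatives by $g-1=\sum_j(m_j-1)\,\partial_jg$. Given $g_1,\dots,g_n\in F$, let $x_{ia}$ and $y_{iab}$ be the coefficients of $X_a$ and $X_aX_b$ in the Magnus expansion of $g_i$. Define elements $h_i$ and an automorphism $\varphi$ of $F/F_4$ by
\[ h_i=g_i\prod_a c_a^{-x_{ia}},\qquad \varphi(m_i)=h_i^{-1}m_ih_i. \]

\begin{theoC}
The links $L$ and $L'$ are $C_4$-equivalent if and only if their corresponding components share the invariants $a_2$ and $v_3$, and the following system has a solution $g_1,\dots,g_n\in F$:
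\[
(\star)\quad\left\{
\begin{array}{ll}
\lambda_j'=h_j\,\varphi(\lambda_j)\,h_j^{-1}\,\prod_i\big((\partial_jg_i)*\varphi(c_i)\big) & (1\le j\le n),\\[4pt]
w_{\sigma'}(ij)-w_\sigma(ij)=\mu_\sigma(ij)(x_{ii}+x_{jj}-x_{ij}-x_{ji})\\
\hspace{3.6cm}+\,2(x_{ij}x_{ji}-y_{iji}-y_{jij}) & (1\le i<j\le n).
\end{array}\right.
\]
\end{theoC}

Only the classes of the $g_i$ modulo $F_3$ matter, so there are finitely many integer unknowns. Modulo $F_2$, the first line says that the linking numbers agree. Modulo $F_3$, it gives the equations for $\mu(ijk)$ of \cite[Thm.~1]{MY24}, with $x_{ij}$ replaced by $-x_{ji}$.

\medskip
As in \cite{HL90,MY24}, the proofs have three steps. We classify bottom tangles in Section~\ref{sec:tangles}, building on work of Habiro, Massuyeau and Stanford. There we also prove the Goussarov--Habiro conjecture for $k\le11$ (Theorem~\ref{thm:GH}). In Section~\ref{sec:Markov} we find explicit generators for the group in the Habegger--Meilhan theorem. The last two sections study the action of this group.

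\begin{rem}
We make no claim about the efficiency of the algorithm in Theorem~1. We do not know whether $d=k-1$ suffices for $k\ge12$, nor whether Corollary~\ref{cor:all} holds for rational invariants.
\end{rem}

\begin{convention}
We fix $k\ge2$, the case $k=1$ being trivial. Finite type invariants take values in arbitrary abelian groups unless otherwise stated. The product $xy$ of two tangles is obtained by placing $x$ on top of $y$.
\end{convention}

\section{Clasper calculus up to $C_k$-moves}

\subsection{Claspers and string links}
We use the terminology of \cite{H}, in the form recalled in \cite[\S2]{MY24}. A \emph{$C_j$-tree} is a tree clasper with $k_0=j+1$ disk leaves. It is \emph{simple} if each leaf meets the tangle once. Surgeries along $C_j$-trees generate the $C_j$-equivalence, and simple trees suffice \cite[Thm.~3.17]{H}. We write $\1_T$ for the result of surgery on the trivial string link along $T$. The \emph{type} of such a tree consists of the abstract tree, the strands met by each leaf, and the order of the leaves along each strand.

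Let $H$ and $G$ be the monoids of $C_k$-classes of string links with $n$ and $2n$ components, respectively. Let $H_j$ and $G_j$ consist of the classes of $C_j$-trivial string links, so that $H_1=H$ and $H_k=1$. The following facts are stated for $H$ and hold equally for $G$. See \cite[\S4 and Thm.~5.4]{H} for (1)--(3), and \cite[\S3]{MY10} for (2)--(4).

\begin{lem}\label{lem:calculus}
\begin{enumerate}
\item $H$ is a finitely generated nilpotent group, and $[H_i,H_j]\subset H_{i+j}$. The group $H_j/H_{j+1}$ is generated by the $\1_T$, for $T$ a simple $C_j$-tree.
\item Passing an edge of a $C_j$-tree across a strand or an edge, or giving it a full twist, preserves the result of surgery up to $C_{j+1}$-equivalence. A half-twist changes the class of $\1_T$ in $H_j/H_{j+1}$ to its opposite. Thus, for $T$ simple, this class is determined up to sign by the type of $T$.
\item If splitting a leaf of a $C_j$-tree $T$ gives trees $T_1$ and $T_2$, then $\1_T=\1_{T_1}+\1_{T_2}$ in $H_j/H_{j+1}$.
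\item The IHX relation holds in $H_j/H_{j+1}$. In $H_3/H_4$, a simple tree with leaves on strands $a,a,a,b$ is a sum of simple trees with leaves on strands $a,a,b,b$.
\end{enumerate}
\end{lem}

Let $O$ be the trivial bottom tangle. Let $O^*$ be its reflection in a horizontal plane, a union of $n$ cups. Then $\widehat\sigma=\sigma O^*$. For an $n$-string link $\rho$, let $\iota(\rho)$ be the $2n$-string link whose odd strands form $\rho$ and whose even strands are trivial and lie behind $\rho$. The map $\iota$ is multiplicative, and $\rho\mapsto O\iota(\rho)$ is the usual bijection from string links to bottom tangles. It identifies $H$ with the set of $C_k$-classes of bottom tangles, on which $G$ acts from the right.

\subsection{Doubled trees}
Let $\mathcal S$ be the monoid of $2n$-string links $s$ such that $sO^*$ is isotopic to $O^*$. Clearly $\widehat{\sigma s}=\widehat\sigma$ for $s\in\mathcal S$. The next definition extends the claspers $\tau_{ij}$ and $\nu_{ij}$ of \cite{MY24} to all degrees.

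\begin{defi}\label{def:doubled}
A tree for the trivial $2n$-string link is \emph{doubled} if all its leaves are simple except one, which is a standard horizontal disk that meets exactly the strands $2i-1$ and $2i$, for some $i$, and lies below the rest of the tree. Choose one doubled $C_j$-tree of each type, for $1\le j<k$. Let $t_1,\dots,t_r$ be the resulting string links, listed by nondecreasing degree.
\end{defi}

For any doubled tree $T$ we have $\1_T\in\mathcal S$, since in $\1_TO^*$ the doubled leaf slides off the $i$th cup.

\section{Invariants}

\subsection{Finite type invariants}
In the free abelian group on the $n$-component links, string links or bottom tangles, let $J_d$ be spanned by the resolutions of singular objects with $d$ double points. An invariant has \emph{degree $\le d$} if it vanishes on $J_{d+1}$. Such an invariant is preserved by $C_{d+1}$-moves \cite[\S6]{H}. Moreover, for a $C_d$-trivial $\rho$, its variation from $\sigma$ to $\sigma\iota(\rho)$ is independent of $\sigma$, hence additive in $\rho$. Indeed $(\sigma-O)(\iota(\rho)-\1)\in J_{d+1}$.

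For a subgroup $K\subset H$ and $d\ge1$, let $\Delta_d(K)$ be the ideal of $\Z K$ spanned by the products
\[ (y_1-1)\cdots(y_q-1),\qquad y_a\in K\cap H_{j_a},\quad j_1+\dots+j_q\ge d. \]
For $d\le0$ set $\Delta_d(K)=\Z K$. We write $I$ for augmentation ideals. Since $H_k=1$, we have
\begin{equation}\label{eq:cofinal}
\Delta_{m(k-1)}(H)\subset I^m .
\end{equation}
We shall use the following two results on string links.

\begin{theo}[{Habiro \cite[Prop.~6.10]{H}}]\label{thm:Habiro}
The image of $J_d$ in $\Z H$ is $\Delta_d(H)$.
\end{theo}

\begin{theo}[{Stanford \cite[\S3]{St02}, see also \cite{St96}}]\label{thm:Stanford}
The free abelian group on $n$-string links, modulo $J_{d+1}$, has the following finite presentation. The generators are singular string links, one for each chord diagram with at most $d$ chords. The relations are topological $1$-term and $4$-term relations, one for each combinatorial configuration of order $\le d$. Any singular string link, in particular each term of a relation, is effectively rewritten in the generators by crossing changes.
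\end{theo}

\subsection{Milnor invariants and the Conway polynomial}\label{sec:milnor}
Let $\la_i$ and $\lb_i$ be the standard loops around $p_{2i-1}$ and $p_{2i}$ in the punctured disk, each linking an upward strand positively. Loops are composed from left to right. The basepoint is chosen on $\partial D^2$ so that $\la_1\lb_1\cdots\la_n\lb_n$ is the boundary loop.

By Stallings' theorem \cite{Sta}, the map $m_i\mapsto\la_i$ identifies $F/F_q$ with the corresponding nilpotent quotient of the group of $\sigma$. The \emph{longitude} $\lambda_i$ follows a parallel copy of $\sigma_i$, is joined to the basepoint along the tails of $\la_i$ and $\lb_i$, and has exponent sum zero in $m_i$. Then $\lb_i^{-1}=\lambda_i^{-1}m_i\lambda_i$, so that
\[ \la_i\lb_i=c_i\qquad\text{and}\qquad c_1\cdots c_n=1 . \]
The Milnor invariant $\mu_\sigma(i_1\dots i_qi)$ is the coefficient of $X_{i_1}\cdots X_{i_q}$ in the Magnus expansion $m_a\mapsto1+X_a$ of $\lambda_i$.

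We recall three standard properties; see \cite[\S7]{H} and \cite{MY08}.
\begin{itemize}
\item The longitudes modulo $F_j$ are invariant under $C_j$-moves.
\item Modulo $F_{j+1}$, the $i$th longitude of $\1_T$, for a simple $C_j$-tree $T$ with $j\ge2$, has one factor for each leaf on strand $i$. This factor is, up to inversion, the iterated commutator given by $T$ rooted at that leaf.
\item If the longitudes of $\rho$ lie in $F_j$, then stacking $\iota(\rho)$ multiplies each $\lambda_i$ by the $i$th longitude of $\rho$, modulo $F_{j+1}$.
\end{itemize}

The next lemma is a low degree instance of Levine's factorization of the Conway polynomial \cite{Le}. We include a direct proof.

\begin{lem}\label{lem:Levine}
There is a sign $\varepsilon$ such that, for $2$-component bottom tangles with linking number $l$, the quantity $a_3(\widehat\sigma)-l\,w_\sigma(12)-\varepsilon\mu_\sigma(1122)$ depends only on $l$.
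\end{lem}
\begin{proof}
For links with linking number zero, $a_3=\varepsilon\overline\mu(1122)$ for a universal sign $\varepsilon$, since both are the Sato--Levine invariant up to sign \cite{Co85,Co90}.

Our quantity is $C_4$-invariant. So it suffices to compare $\sigma$ with $\sigma\iota(\rho)$, where $\rho$ has linking number zero. The longitudes of $\rho$ lie in $F_3$, hence $\mu(1122)$ changes by $\mu_\rho(1122)$.

The string link $\rho$ is trivialized by self-crossing changes. Smoothing one such crossing splits off a loop. Let $q$ be its linking number with the other component, and $q'$ that with the rest of its own component. The skein relation shows that $w(12)$ jumps by $q+q'$. Combined with Hoste's formula $a_2=l_{12}l_{13}+l_{12}l_{23}+l_{13}l_{23}$ for $3$-component links \cite{Ho}, it shows that $a_3$ jumps by $q(l-q)+q'l$. So $a_3-l\,w(12)$ jumps by $-q^2$, which does not depend on $\sigma$. Taking $\sigma=O$, we see that its total change is $a_3(\widehat\rho)=\varepsilon\mu_\rho(1122)$.
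\end{proof}

\section{Classification results for bottom tangles}\label{sec:tangles}

Let $M_d$ be the free abelian group on $n$-component bottom tangles, modulo $J_{d+1}$ and modulo differences of $C_k$-equivalent tangles. Let $v^{(d)}(\sigma)\in M_d$ be the class of $\sigma$. By Theorem~\ref{thm:Habiro}, $M_d=\Z H/\Delta_{d+1}(H)$. Hence $v^{(d)}$ classifies bottom tangles up to $C_k$-equivalence if and only if the group
\[ D_{d+1}=H\cap(1+\Delta_{d+1}(H)) \]
is trivial. This section proves the following two results.

\begin{theo}\label{thm:tangles}
Given $n$, $k$ and $d$, one can compute a finite presentation of $M_d$, the values of $v^{(d)}$, and the action on $M_d$ of any $2n$-string link. Given $n$ and $k$, one can compute an integer $d$ such that $D_{d+1}=1$.
\end{theo}

\begin{theo}\label{thm:GH}
For $k\le11$ we have $D_k=1$. Thus, for $k\le11$, two string links are $C_k$-equivalent if and only if they share all finite type invariants of degree $<k$.
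\end{theo}

The translation of the Goussarov--Habiro conjecture into a question on $D_k$, and the existence of some $d$ with $D_{d+1}=1$, are due to Massuyeau \cite{Mas}.

\subsection{Orbits of unipotent actions}
Let $M^j$ be the image of $J_j$ in $M_d$, so that $M^{d+1}=0$. Since $s-\1\in J_1$ for every string link $s$, the group $G$ acts trivially on each $M^j/M^{j+1}$. We use the standard algorithm for such actions, which also underlies \cite{HL90}.

\begin{lem}\label{lem:orbit}
Suppose that the filtered group $M_d$ is given, together with the action of finitely many elements of $G$ generating a subgroup $\Gamma$. Let $u,u'\in M_d$ be congruent modulo $M^1$. By solving at most $d$ linear systems over $\Z$, one can decide whether $u'\in u\Gamma$ and, if so, find words generating the stabilizer of $u'$ in $\Gamma$.
\end{lem}
\begin{proof}
Let $\Gamma^j$ be the stabilizer of $u'$ modulo $M^j$. Suppose we have found $u_j\in u\Gamma$ congruent to $u'$ modulo $M^j$, and words $s_1,\dots,s_q$ generating $\Gamma^j$. For $j=1$ we take $u$ and the given generators.

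Any element carrying $u_j$ to $u'$ lies in $\Gamma^j$. The map
\[ \delta:\Gamma^j\to M^j/M^{j+1},\qquad \delta(s)=u's-u'=u_js-u_j, \]
is a homomorphism with kernel $\Gamma^{j+1}$. Consider the linear system $\sum_ax_a\delta(s_a)=u'-u_j$ in $M^j/M^{j+1}$. If it has no solution, then $u'\notin u\Gamma$. Otherwise, pick a solution and set $u_{j+1}=u_j\prod_as_a^{x_a}$.

Since $\Gamma$ is nilpotent of class $<k$, the iterated commutators of the $s_a$ of lengths $2,\dots,k-1$ generate $[\Gamma^j,\Gamma^j]$. Adding the elements $\prod_as_a^{x_a}$, for $x$ in a basis of solutions of the homogeneous system, gives generators of $\Gamma^{j+1}$. The process ends at $j=d+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tangles}}
By Theorem~\ref{thm:Stanford}, the first assertion only requires a finite set spanning the differences of $C_k$-equivalent tangles modulo $J_{d+1}$.

Up to isotopy, surgery along a simple $C_k$-tree is one of finitely many replacements inside a fixed ball $B$. Fix one of them. Fix also one of the finitely many ways in which the outer tangle $\theta\subset(D^2\times[0,1])\setminus B$ connects its endpoints. Let $\delta(\theta)$ be the difference of the two resulting bottom tangles, and extend $\delta$ to singular $\theta$ by resolving double points. The complement of $B$ is simply connected, so two singular outer tangles with the same chord diagram are related by crossing changes. By downward induction on the number of double points, it suffices to take $\delta(\theta)$ for one $\theta$ per chord diagram with at most $d$ chords. This proves the first assertion.

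Next we recall why $D_{d+1}=1$ for large $d$. The group $H$ is residually finite and has finite torsion subgroup. So it embeds in the product of a finitely generated torsion-free nilpotent group and finitely many finite groups $P$ of prime power order. The first factor has a faithful unitriangular representation over $\Z$ \cite{Se}, and the augmentation ideal of $(\Z/p)[P]$ is nilpotent for a $p$-group $P$. Hence $H\cap(1+I^m)=1$ for some $m$, and we conclude by \eqref{eq:cofinal}.

Finally, $D_{d+1}$ is the stabilizer of $v^{(d)}(O)$ for the action of $H$ through $\iota$. For each $d$, Lemma~\ref{lem:orbit} gives finitely many words in the generators of $H$ which generate it. If a word is trivial in $H$, an exhaustive search through Reidemeister moves and $C_k$-moves eventually shows this; string links representing the inverses of the generators are found by the same kind of search. Run these searches for all $d$ in parallel, and stop once all the words for some $d$ have been shown trivial. By the previous paragraph, this happens in finite time. \qed

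\subsection{Proof of Theorem~\ref{thm:GH}}
The following lemma adapts the method of Jennings and Hall for dimension subgroups; see \cite{Pa}.

\begin{lem}\label{lem:retract}
Let $H_w\supset K\supset K'\supset H_{w+1}$ be subgroups with $K/K'\cong\Z$. Then $\Delta_d(K)\cap\Z K'=\Delta_d(K')$ for all $d$.
\end{lem}
\begin{proof}
Write $K=\langle t\rangle\ltimes K'$, and set
\[ \Theta_d=\sum_{e\ge0}\Z[t^{\pm1}]\,(t-1)^e\,\Delta_{d-ew}(K'). \]
For $y\in K'\cap H_j$ we have $t^{\mp1}yt^{\pm1}\in yH_{j+w}$. It follows that $t^{\mp1}zt^{\pm1}-z\in\Delta_{j+w}(K')$ for all $z\in\Delta_j(K')$; this includes $j=0$, because $K'\subset H_w$. So $\Theta_d$ is a right ideal of $\Z K$, and the identity
\[ z(t-1)=(t-1)z+t(t^{-1}zt-z) \]
gives $\Theta_d(t-1)\subset\Theta_{d+w}$.

Let $x\in K\cap H_j$. If $j>w$, then $x\in K'$. If $j\le w$, write $x-1=(t^a-1)y+(y-1)$ with $y\in K'$. In both cases $\Theta_d(x-1)\subset\Theta_{d+j}$. Since $1\in\Theta_0$, we obtain $\Delta_d(K)\subset\Theta_d$.

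The linear map $\Z K\to\Z K'$ given by $t^ay\mapsto y$ fixes $\Z K'$ and kills the summands of $\Theta_d$ with $e>0$. It therefore sends $\Theta_d$ into $\Delta_d(K')$, which proves the lemma.
\end{proof}

By \cite[\S2]{MY10}, for $j\le4$ the rational invariants of degree $\le j$ classify string links up to $C_{j+1}$-equivalence. So we may assume $k>5$. The same result shows that $D_k\subset H_5$, and that $H_j/H_{j+1}$ is free abelian for $j\le4$.

Let $h\in D_k$. Refine $H_1\supset\dots\supset H_5$ to a series with infinite cyclic quotients. Applying Lemma~\ref{lem:retract} at each step gives $h-1\in\Delta_k(H_5)$. The group $H_5/H_{10}$ is abelian, and the linear extension $\Z H_5\to H_5/H_{10}$ of the projection kills $I^2$, hence also $\Delta_k(H_5)$. Thus $h\in H_{10}$. This settles the case $k\le10$.

Now let $k=11$, and let $\chi:H_{10}\to\Q/\Z$ be any homomorphism. Then $\chi([x,y])$ is an alternating bilinear form on $H_5/H_6$. Its upper triangular part $b$, with respect to a decomposition into cyclic groups, is bilinear and satisfies $b(x,y)-b(y,x)=\chi([x,y])$. Let $\widetilde H$ be the set $H_5\times\Q/\Z$ with the group law
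\[ (x,a)(y,a')=(xy,\,a+a'-b(x,y)). \]
Its commutators have the form $([x,y],-\chi([x,y]))$. So the homomorphism $(z,a)\mapsto\chi(z)+a$ on $H_{10}\times\Q/\Z$ vanishes on $[\widetilde H,\widetilde H]$. As $\Q/\Z$ is divisible, it extends to $\widetilde H$.

Let $f(x)$ be the value of this extension at $(x,0)$, and extend $f$ linearly to $\Z H_5$. Then $f((x-1)(y-1))=b(x,y)$. Hence $f$ vanishes on $I^3$, and on $(x-1)(y-1)$ whenever $x$ or $y$ lies in $H_6$. So $f$ vanishes on $\Delta_{11}(H_5)$, and $\chi(h)=f(h-1)=0$. Since $\chi$ is arbitrary, $h=1$. \qed

\section{From bottom tangles to links}\label{sec:Markov}

Let $S$ and $S^*$ be the subgroups of $G$ defined by $sO^*\Ck O^*$ and by $Os\Ck O$, respectively. In the next statement, the equivalence of (1) and (2) is the structure theorem of \cite[\S4]{HM}. Conditions (3) and (4) make it explicit.

\begin{theo}\label{thm:Markov}
Let $\sigma=O\iota(\rho)$ and $\sigma'=O\iota(\rho')$. The following are equivalent.
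\begin{enumerate}
\item $\widehat\sigma$ and $\widehat{\sigma'}$ are $C_k$-equivalent.
\item $\iota(\rho')$ lies in the double coset $S^*\iota(\rho)S$.
\item $\sigma'\Ck\sigma\,t_1^{x_1}\cdots t_r^{x_r}$ for some integers $x_1,\dots,x_r$.
\item $\sigma'\Ck\sigma s$ for some $s\in\mathcal S$.
\end{enumerate}
\end{theo}

We deduce it from the following proposition, proved at the end of the section.

\begin{prop}\label{prop:gen}
Every element of $S$ has the form $t_1^{x_1}\cdots t_r^{x_r}$, and is represented by an element of $\mathcal S$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:Markov}]
Condition (2) says that the classes of $\sigma$ and $\sigma'$ lie in one $S$-orbit. So (2), (3) and (4) are equivalent by Proposition~\ref{prop:gen}, and they imply (1).

We recall from \cite{HM} why (1) implies (2). A $C_k$-move on a link can be performed away from the closing arcs, so we may assume that the closures are isotopic. The basing lemma of Habegger and Lin (\cite{HL98}, restated in \cite[\S2]{HM}) then gives a $2n$-string link $\Sigma$ with $O\Sigma=O\iota(\rho)$ and $\Sigma O^*=\iota(\rho')O^*$. (These papers order the $2n$ strands differently, which amounts to conjugating by a fixed braid.) Hence $\Sigma\in S^*\iota(\rho)$ and $\iota(\rho')\in\Sigma S$.
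\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gen}]
Fix $j<k$. Let $T$ be a simple $C_j$-tree for the trivial $2n$-string link, with a leaf on an even strand $2i$. Replacing the lowest such leaf by a doubled leaf defines a type of doubled tree. Let $t_a$ be its chosen representative, and split the doubled leaf. Lemma~\ref{lem:calculus}~(2) and (3) give $t_a=\pm\1_T\pm\1_{T'}$ in $G_j/G_{j+1}$, where $T'$ has one leaf fewer than $T$ on even strands. A simple tree with no leaf on even strands represents an element of $\iota(H_j)$, by Lemma~\ref{lem:calculus}~(2). By induction, $G_j/G_{j+1}$ is generated by $\iota(H_j)$ and the $t_a$ of degree $j$.

Let $s\in S\cap G_j$. Write $s\equiv\kappa\,\iota(\rho)$ modulo $G_{j+1}$, where $\rho\in H_j$ and $\kappa$ is an ordered product of powers of the $t_a$ of degree $j$. Since $\kappa^{-1}s\in S$, the tangle $\iota(\rho)O^*$ is $C_{j+1}$-equivalent to $O^*$. This means that $\rho\in H_{j+1}$, so $\kappa^{-1}s\in S\cap G_{j+1}$. The first assertion follows by induction on $j$.

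For the second, run the same induction, replacing each $t_a^{-1}$ in $\kappa$ by the string link obtained from the tree of $t_a$ with a half-twist added. This string link lies in $\mathcal S$, and equals $t_a^{-1}$ modulo $G_{j+1}$.
\end{proof}

\section{Proof of Theorems 1 and 2}

\begin{proof}[Proof of Theorem 1]
Take $d$ from Theorem~\ref{thm:tangles}, or take $d=k-1$ if $k\le11$ (Theorem~\ref{thm:GH}). Set $M=M_d$ and $v=v^{(d)}$, and let $A_a$ be the action of $t_a$ on $M$. These data are computable by Theorem~\ref{thm:tangles}. We have $(A_a-1)^{d+1}=0$, so $A_a^x=\sum_{j\le d}\binom xj(A_a-1)^j$ is polynomial in $x$.

Since $v$ classifies bottom tangles up to $C_k$-equivalence, the system has a solution exactly when condition (3) of Theorem~\ref{thm:Markov} holds. By Proposition~\ref{prop:gen}, this means that $v(\sigma')\in v(\sigma)S$. Lemma~\ref{lem:orbit} decides whether this is the case.
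\end{proof}

\begin{proof}[Proof of Theorem 2 (1)]
The `only if' part is clear. Suppose that the closures $L$ of $\rho$ and $L'$ of $\rho'$ are not $C_k$-equivalent. By Theorem~\ref{thm:Markov}, $\iota(\rho')\notin S^*\iota(\rho)S$.

Lennox and Wilson \cite{LW} proved that a product of two subgroups of a polycyclic group is closed in the profinite topology. A double coset is a translate of such a product. So there is a finite quotient of $G$ in which the image of $\iota(\rho')$ still lies outside the image of the double coset. This quotient is nilpotent, so it and all its subgroups are the products of their Sylow subgroups. Projecting to a suitable factor, we get a homomorphism $\pi$ from $G$ to a finite $p$-group $P$ with $\pi\iota(\rho')\notin\pi(S^*\iota(\rho)S)$.

Let $\chi:P\to\Z/p$ be the indicator function of $\pi(S^*\iota(\rho)S)$. For an $n$-string link $\tau$, set $f(\widehat\tau)=\chi(\pi\iota(\tau))$. By Theorem~\ref{thm:Markov}, $f$ is a well-defined $C_k$-invariant of links. We have $f(L)=1$ and $f(L')=0$.

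It remains to see that $f$ has finite type. Choose $m$ such that $I^m=0$ in $(\Z/p)[P]$. A singular link with $m(k-1)$ double points is the closure of a singular string link. By Theorem~\ref{thm:Habiro} and \eqref{eq:cofinal}, the latter maps into $I^m\subset\Z H$, hence to zero in $(\Z/p)[P]$. So $f$ vanishes on it.
\end{proof}

Corollary~\ref{cor:all} follows, since $C_{d+1}$-moves preserve invariants of degree $\le d$.

\begin{rem}
On $n$-component tangles, $C_n$-equivalence implies link-homotopy. Take $k=n$, and replace $S$ and $S^*$ by the stabilizers of the link-homotopy classes of $O^*$ and $O$. The proof of (1)$\Leftrightarrow$(2) in Theorem~\ref{thm:Markov} and the proof above apply unchanged. Hence links are classified up to link-homotopy by their finite type link-homotopy invariants with values in the groups $\Z/p$. In contrast, for $n\le5$ the rational ones are polynomials in the linking numbers \cite{MT}.
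\end{rem}

\begin{proof}[Proof of Theorem 2 (2)]
We may assume $d\ge2$ and, after adding split trivial components, $n=3$. Let $V$ be the free abelian group on $3$-component links modulo $J_{d+1}$. It is finitely generated, so we can choose a prime $p$ such that $V$ has no $p$-torsion.

Let $B$ be the free group of pure $3$-braids generated by the loops $\alpha$ and $\beta$ of the third strand around the first and second strands. Closure defines a linear map $\mathrm{cl}:\Z B\to V$. As in \cite[\S5]{HM}, we use that it vanishes on $I^{d+1}$ and satisfies $\mathrm{cl}(xy)=\mathrm{cl}(yx)$. It thus induces a conjugation invariant map from $\Lambda=\Z[1/p]B/I^{d+1}$ to $V\otimes\Z[1/p]$.

The binomial coefficients $\binom{1/p}{j}$ lie in $\Z[1/p]$. So $\beta_0=\sum_j\binom{1/p}{j}(\beta-1)^j$ is a $p$th root of $\beta$ in $\Lambda$. The group of units generated by $\alpha$ and $\beta_0$ is nilpotent. The image of $B$ contains a power of each generator, so it has finite index. Hence there are $q\ge1$ and $\omega\in B$ with $\omega=\beta_0\alpha^q\beta_0^{-1}$ in $\Lambda$. The closures of $\omega$ and $\alpha^q$ agree in $V\otimes\Z[1/p]$, and therefore in $V$.

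On the other hand, the Magnus expansion of $\omega$ is
\[ 1+qX_1+\tbinom q2X_1^2+\tfrac qp(X_2X_1-X_1X_2)+\cdots . \]
Both closures have linking numbers $0$, $q$, $0$. So $\overline\mu(123)$ is defined modulo $q$, and its two values are $\pm q/p$ and $0$. These are distinct, and $\overline\mu(123)$ is invariant under $C_3$-moves and link-homotopy.
\end{proof}

\section{Proof of Theorem 3}

In this section $k=4$. Let $g=(g_1,\dots,g_n)\in F^n$, and let $e$ be a symmetric integer matrix with zero diagonal. Denote by $(\star)_{g,e}$ the system obtained from $(\star)$ by taking $h_i=g_i\prod_ac_a^{e_{ia}-x_{ia}}$ and adding $2\mu_\sigma(ij)e_{ij}$ to the right-hand side of the second equation. Thus $(\star)$ is $(\star)_{g,0}$. We need two results.

\begin{prop}\label{prop:variation}
\begin{enumerate}
\item Each $s\in\mathcal S$ determines a pair $(g,e)$, with $g$ defined modulo $F_4$, such that $(\star)_{g,e}$ holds for all $\sigma$ and $\sigma'=\sigma s$.
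\item Every pair $(g,0)$ arises in this way.
\item If $\sigma$ and $\sigma'$ satisfy $(\star)_{g,e}$, then they satisfy $(\star)_{\tilde g,0}$ for some $\tilde g$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:enough}
If two bottom tangles share the longitudes in $F/F_4$, the invariants $w(ij)$, and the invariants $a_2$ and $v_3$ of each component, then their closures are $C_4$-equivalent.
\end{lem}

\begin{proof}[Proof of Theorem 3]
All invariants in the statement are preserved by $C_4$-moves on bottom tangles. So the `only if' part follows from Theorem~\ref{thm:Markov}~(4) and Proposition~\ref{prop:variation}~(1) and (3). Conversely, let $g$ be a solution of $(\star)$, and choose $s\in\mathcal S$ realizing $(g,0)$. Then Lemma~\ref{lem:enough} applies to $\sigma s$ and $\sigma'$, whose closures are $L$ and $L'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:variation}}

\subsubsection*{The pair $(g,e)$}
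Orient all strands of $s$ upward. Let $N$ be the group of $s$ modulo the fourth term of its lower central series. It is free nilpotent on the top loops $\la_i,\lb_i$, and also on the bottom loops $\la_i',\lb_i'$. Set $\gamma_i=\la_i\lb_i$ and $\gamma_i'=\la_i'\lb_i'$, so that $\prod\gamma_i=\prod\gamma_i'$. Let $R$ be the normal closure of the $\gamma_i'$. Then $N/R$ is the corresponding quotient of the group of $sO^*$. We identify it with $F/F_4$ by $\la_i'\mapsto m_i$.

Let $\alpha_i$ be the preferred longitude of strand $2i-1$, so that $\la_i'=\alpha_i\la_i\alpha_i^{-1}$. Define $g_i$ as the image of $\alpha_i$ in $N/R$. For $i\neq j$, define $e_{ij}$ as the linking number of strands $2i-1$ and $2j-1$.

Since $sO^*$ is trivial, each $\gamma_i$ lies in $R$. For the same reason, a suitably framed longitude $\beta_i$ of strand $2i$ satisfies $U_i:=\alpha_i\beta_i^{-1}\in R$.

\subsubsection*{Variation of the longitudes}
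From $\lb_i'=\beta_i\lb_i\beta_i^{-1}$ we get
\[ \alpha_i\gamma_i\alpha_i^{-1}=\la_i'U_i\lb_i'U_i^{-1}=(\la_i'U_i\la_i'^{-1})\,\gamma_i'\,U_i^{-1}. \]
The elements $\la_i',\gamma_i'$ form a basis of $N$, so $R/[R,R]$ is a free module over $\Z F/I^3$ on the $\gamma_i'$. In this module the identity reads $g_i\gamma_i=(m_i-1)U_i+\gamma_i'$. Summing over $i$ gives
\[ \sum_j(m_j-1)U_j=\sum_i(g_i-1)\gamma_i=\sum_j(m_j-1)\sum_i(\partial_jg_i)\gamma_i . \]
By freeness,
\begin{equation}\label{eq:U}
U_j\equiv\sum_i(\partial_jg_i)\gamma_i\pmod{I^2\cdot R/[R,R]}.
\end{equation}

Now map $N$ to the nilpotent quotient $F/F_4$ of the group of $\sigma s$, where again $\la_i'=m_i$. Then $R$ maps into $F_2$, so \eqref{eq:U} becomes an equality. Let $h_i$ be the image of $\alpha_i$. In the abelianization of $N$ we have
\[ \alpha_i=\sum_ax_{ia}\la_a'+\sum_a(e_{ia}-x_{ia})\gamma_a' . \]
Since $\sigma s$ and $\sigma$ have the same linking numbers, $\gamma_a'$ maps to $c_a$ modulo $F_3$. Hence $h_i\equiv g_i\prod_ac_a^{e_{ia}-x_{ia}}$ modulo $F_3$, and only this class matters for conjugation.

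The meridians of $\sigma$ map to $h_i^{-1}m_ih_i=\varphi(m_i)$. So its longitudes map to $\varphi(\lambda_i)$, and $\gamma_i$ maps to $\varphi(c_i)$. The $j$th longitude of $\sigma s$ is therefore
\[ \alpha_j\,\varphi(\lambda_j)\,\beta_j^{-1}=h_j\,\varphi(\lambda_j)\,h_j^{-1}\,U_j , \]
whose exponent sum in $m_j$ is indeed zero. With \eqref{eq:U}, this is the first equation of $(\star)_{g,e}$.

\subsubsection*{Variation of $w$}
Deleting the other components, we may assume $n=2$. Let $l=\mu_\sigma(12)$, and let $D$ be the right-hand side of the second equation of $(\star)_{g,e}$. We first show that
\begin{equation}\label{eq:1122}
\mu_{\sigma s}(1122)-\mu_\sigma(1122)=lD .
\end{equation}
Set $z=[m_1,m_2]$. We compute in $F/F_4$ modulo the central element $[m_2,z]$, which does not affect the coefficient of $X_1X_1X_2$. Write $z^{a+bX}=z^a[m_1,z]^b$, and set
\[ t=\tbinom{l+1}2,\qquad u=x_{22}-x_{12},\qquad g_i\equiv m_1^{x_{i1}}m_2^{x_{i2}}z^{\zeta_i}\bmod F_3 . \]
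We have $\lambda_2=m_1^l\nu$ with $\nu\in F_2$, so $c_1=c_2^{-1}=z^{-l+tX}$. Modulo $F_3$, it follows that
\[ h_2h_1^{-1}\equiv m_1^{x_{21}}m_2^{u}z^{\eta}m_1^{-x_{11}},\quad
\eta=\zeta_2-\zeta_1-l(x_{11}+x_{22}-x_{12}-x_{21}+2e_{12}). \]
Moreover $\varphi(z)=z^{1-x_{21}X}$, and $\partial_2g_i$ acts as $x_{i2}-\zeta_iX$. So the second longitude of $\sigma s$ is the product of the three terms
\begin{align*}
h_2\varphi(m_1^l)h_2^{-1}&=m_1^l\,z^{-ul+(ut-l\eta-ulx_{21})X},\\
h_2\varphi(\nu)h_2^{-1}&=\nu,\\
\textstyle\prod_i\big((\partial_2g_i)*\varphi(c_i)\big)&=z^{ul-(ut+ulx_{21}+l(\zeta_2-\zeta_1))X}.
\end{align*}
Hence $\mu(1122)$ changes by $-l(\eta+\zeta_2-\zeta_1+2ux_{21})$. Since $y_{121}=-\zeta_1$ and $y_{212}=x_{21}x_{22}+\zeta_2$, this equals $lD$, proving \eqref{eq:1122}.

The closures of $\sigma$ and $\sigma s$ coincide. So Lemma~\ref{lem:Levine} gives $w_{\sigma s}(12)-w_\sigma(12)=-\varepsilon D$ whenever $l\ne0$. For fixed $s$, the left-hand side is an invariant of $\sigma$ of degree $\le1$, hence an affine function of $l$. So is $D$, and the equality extends to $l=0$.

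To find $\varepsilon$, let $s$ be the positive full twist of strands $1$ and $2$. Then $g_1=m_1^{-1}$, $g_2=1$ and $e=0$, so $D=-l$. In $\sigma s$ these two strands are antiparallel, so the two new crossings are negative. In the knot defining $w$, switching one of them removes the twist, and smoothing it gives $\widehat\sigma$. Thus $w(12)$ changes by $-l$, and $\varepsilon=-1$. This completes the proof of (1).

\subsubsection*{Realization}
Given $g$, let $\psi$ be the automorphism $m_i\mapsto g_i^{-1}m_ig_i$ of $F/F_4$. Choose words $\omega_i$ with $\psi(\omega_i)=g_i$. Starting from $O^*$, pull the tip of each cup along a path, as a thin finger, to a standard position below everything else. This writes $O^*$ as $sO^*$ with $s\in\mathcal S$.

The paths can be taken disjoint and in arbitrary homotopy classes. So we can arrange that $\alpha_i=\omega_i(\la_1,\dots,\la_n)\,\la_i^{q_i}$ in $N/R$, for some integers $q_i$. A full twist of the $i$th finger changes $q_i$ by $\pm1$, so we may assume $q_i=0$. The isomorphism $N/R\to F/F_4$ given by $\la_i\mapsto\psi(m_i)$ then sends $\alpha_i$ to $g_i$ and $\la_i'$ to $m_i$. Thus $s$ realizes $g$.

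Finally, stack below $s$ the $2$-cable of a pure $n$-braid with linking numbers $-e_{ij}$. Its longitudes lie in $R$. So $g$ is unchanged, and $e$ becomes $0$. This proves (2).

\subsubsection*{Elimination of $e$}
Fix $a<b$. Replace $g_a$ by $g_ac_b^{e_{ab}}$, and then replace $e_{ab}=e_{ba}$ by $0$. It suffices to check that the right-hand sides of the system do not change.

We compute in $F_3/F_4$, viewed as the degree $3$ part of the free Lie ring on the $X_i$. Set $\Lambda_i=\sum_j\mu_\sigma(ji)X_j$, so that $c_i$ has leading term $C_i=[\Lambda_i,X_i]$. Modulo $F_3$, the element $h_a$ is unchanged, while $h_b$ loses the factor $c_a^{e_{ab}}$. This factor contributed
\[ e_{ab}\big(\delta_{jb}[C_a,\Lambda_b]+\mu_\sigma(jb)[X_b,C_a]\big) \]
to the equation for $\lambda_j'$. On the other hand, the product over $i$ gains the term $e_{ab}(\partial_jC_b)*C_a$. Since $\partial_jC_b=\mu_\sigma(jb)X_b-\delta_{jb}\Lambda_b$, the two contributions are equal.

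In the equations for $w$, the only coefficient of $g$ that changes is $y_{aba}$, which decreases by $\mu_\sigma(ab)e_{ab}$. This compensates for the loss of the term $2\mu_\sigma(ab)e_{ab}$, and (3) follows. \qed

\subsection{Proof of Lemma~\ref{lem:enough}}
The two tangles $\sigma$ and $\sigma'$ have the same linking numbers. So $\sigma'$ is $C_4$-equivalent to $\sigma\iota(\rho)$ for some $\rho\in H_2$.

The group $H_2/H_3$ is generated by one tree for each of the indices $(i,i,i)$, $(i,i,j)$ with $i<j$, and $(i,j,h)$ with $i<j<h$ \cite{Mei,MY10}. The invariants $a_2$ of the components and the triple linking numbers show that the first and third kinds have coefficient zero in $\rho$. A delta move on a knot changes $a_2$ by $\pm1$ \cite{Ok}, so $w(ij)$ does the same for the second kind. Hence $\rho\in H_3$.

Let $T$ be a simple $C_3$-tree for the trivial $n$-string link, and let $\tau$ be any bottom tangle. In the closure of $\tau\iota(\1_T)$, slide the lowest leaf on some strand around the closed component until it becomes the highest. By Lemma~\ref{lem:calculus}~(2), this closure is $C_4$-equivalent to that of $\tau\iota(\1_{T'})$, where the tree $T'$ has the new order of leaves and does not depend on $\tau$. Let $Z\subset H_3$ be the subgroup generated by all differences $\1_T-\1_{T'}$. As $\tau$ is arbitrary, stacking an element of $Z$ preserves the $C_4$-class of any closure. So it suffices to show that $\rho\in Z$.

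Write $(ab|cd)$ for a simple $C_3$-tree with leaves on strands $a,b$ at one node and on strands $c,d$ at the other. Modulo $Z$, the order of the leaves is irrelevant on a strand carrying only two of them. By Lemma~\ref{lem:calculus}~(4), the group $H_3/Z$ is therefore generated by the following elements, where distinct letters denote distinct indices:
\begin{itemize}
\item for each $a$, a generator of the cyclic group of $C_3$-trivial local knots on strand $a$;
\item for each pair $\{a,b\}$, one tree $(ab|ab)$;
\item for each $a$ and each pair $\{b,c\}$, one tree $(ab|ac)$;
\item for $a<b<c<d$, two trees $(ab|cd)$ and $(ac|bd)$.
\end{itemize}

The invariants $v_3$ of the components and the Milnor invariants of length $4$ are homomorphisms on $H_3$. They depend only on the $C_4$-class of the closure, so they vanish on $Z$. The local knots are detected by $v_3$. Each of the other generators affects only the Milnor invariants with its own multiset of indices. We have $\mu(aabb)=\pm2$ on $(ab|ab)$, and $\mu(baac)=\pm1$ on $(ab|ac)$. The last two trees have $d$th longitudes $[[m_a,m_b],m_c]^{\pm1}$ and $[[m_a,m_c],m_b]^{\pm1}$, which are independent.

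The generators thus have linearly independent images, so these invariants are jointly injective on $H_3/Z$. By hypothesis they all vanish on $\rho$. Hence $\rho\in Z$. \qed

\end{document}
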